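\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{\textbf{Manifolds with positive Ricci curvature and no smooth minimal hypersurface of low index}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$ we construct a closed, simply connected manifold with positive Ricci curvature that contains no smooth closed embedded minimal hypersurface of Morse index at most $k$. No bound on the area is assumed. On this manifold the Allen--Cahn and Almgren--Pitts minmax constructions with at most $k$ parameters yield only singular hypersurfaces. In particular, the singular set allowed in Bellettini's multiplicity-$1$ theorem does occur. The dimension of these examples grows with $k$. Without the curvature condition we find, for every $n\geq 7$ and every $k$, a closed $(n+1)$-manifold whose first $k$ minmax hypersurfaces have singular sets of dimension exactly $n-7$.
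\end{abstract}

\section{Introduction}

Every closed Riemannian manifold $N^{n+1}$, $n\geq 2$, contains a closed embedded minimal hypersurface that is smooth outside a set of dimension at most $n-7$. This is due to Almgren, Pitts \cite{Pit} and Schoen--Simon \cite{SS}; Guaraco \cite{Gua} gave a second proof by means of the Allen--Cahn energy. If the Ricci curvature is positive, the one-parameter minmax hypersurface is connected and two-sided, and has multiplicity $1$. See \cite{Zhou,KMN,Ram} for the Almgren--Pitts construction and Bellettini \cite{Bel} for the Allen--Cahn one. For $n\geq 7$ all these theorems allow a singular set.

Singular minimal hypersurfaces certainly exist. The Simons cone is area minimizing \cite{BDG}, Smale \cite{Sma} constructed singular minimizers in homology, and Marshall-Stevens and Niu \cite{MSN} constructed singular isoperimetric regions. An existence theorem, however, needs to find only one hypersurface. The round $S^8$ contains singular ones, and minmax finds the equator. Smooth hypersurfaces are known to exist for \emph{generic} metrics: in dimension $8$ by Chodosh--Liokumovich--Spolaor \cite{CLS} (positive Ricci curvature) and Li--Wang \cite{LW}, and in dimensions $9$ to $11$, with positive Ricci curvature, by Caniato, Gaudet, Sarnataro, Schulze and Talipov \cite{CGSST}. One may then hope that under positive Ricci curvature genericity is superfluous, if necessary after adding a few parameters to the minmax. We show that it is not.

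\begin{thm}\label{thm:main}
For every $k\geq 1$ there is a closed, simply connected Riemannian manifold with positive Ricci curvature that contains no smooth closed embedded minimal hypersurface of Morse index at most $k$.
\end{thm}

The manifold is a product of spheres, with a metric that is not a product. A minmax with $p$ parameters yields hypersurfaces of index at most $p$, so we obtain:

\begin{cor}\label{cor:minmax}
On the manifold of Theorem \ref{thm:main}, every minimal hypersurface produced by the Allen--Cahn or Almgren--Pitts minmax with at most $k$ parameters has a non-empty singular set. This applies in particular to the hypersurface of \cite[Theorem 1.1]{Bel}.
\end{cor}

Our second result keeps the dimension fixed and shows that the bound $n-7$ is attained by minmax hypersurfaces. We write $\omega_k$ for the $k$-th width and $T^l$ for the $l$-torus ($T^0$ is a point).

\begin{thm}\label{thm:fixed}
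Let $B$ be a closed connected $8$-manifold, $n\geq 7$ and $k\geq 1$. There is a metric on $N=B\times T^{n-7}$ with the following property. If $M\subset N$ is a minimal hypersurface of index at most $k$ and area at most $\omega_k(N)$, then $\overline M\setminus M$ is a torus of dimension $n-7$. In particular this holds for every minmax hypersurface with at most $k$ parameters.
\end{thm}

\begin{oss}
We do not decide whether there is a closed manifold with no smooth closed embedded minimal hypersurface at all. Theorem \ref{thm:fixed} shows that, already in dimension $8$, a proof of smooth existence for all metrics cannot come from the first $k$ widths with $k$ independent of the metric. In Theorem \ref{thm:main} the dimension depends on $k$, and the proof gives no explicit value for it.
\end{oss}

\subsection{Strategy}

The model for Theorem \ref{thm:main} is $\R^d$ with the anisotropic Gaussian weight
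$$\exp\Big(-\frac12\sum_{j}(1+j\eps)z_j^2\Big),$$
where $d$ is larger than $k$ and $\eps$ is small. A weighted minimal hypersurface of low index should be a hyperplane, much as for self-shrinkers \cite{CM}, and the anisotropy leaves only the coordinate hyperplanes $\{z_j=0\}$. These are smooth. The point is that the same Gaussian space is a limit of closed manifolds in which the coordinate hyperplanes carry singularities, placed far out in the tails of the weight.

We take $d$ copies of a thin, rotationally symmetric, positively curved sphere $Y$ of large dimension $m$. The height functions $y_1,\dots,y_d$ are almost independent Gaussian variables. We choose $z_1,z_2=(y_1\mp y_2)/\sqrt2$, and so on, and create the anisotropy by a conformal factor. The set $\{y_1=y_2\}$ passes through the points where the first two factors are both at a pole, and there it is a Simons cone. (High-dimensional Gaussian limits are used in a related spirit by de Dios Pont \cite{dDP} for the hot spots problem.)

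Let $M$ be smooth, with index at most $k$. We show that some $z_j$ vanishes \emph{identically} on $M$, which is impossible. There are three steps.

First we bound the area. Testing the second variation with linear functions of $z$ shows that the second fundamental form is small in $L^2$, away from a set of small capacity. By the eigenvalue estimate of Choi--Wang \cite{CW}, the unit normal is then almost constant. By the divergence theorem, the area is at most that of one hyperplane, up to a small error.

Second, we make $Y$ thin. The Jacobi fields generated by rotations force $M$ to be almost invariant, and Allard's theorem shows that, in the region that carries the Gaussian mass, $M$ is a graph over a hyperplane.

Third, we pass from closeness to equality. We have no pointwise information in the tails, where the singularities are. Instead we use Hardy inequalities, valid on every minimal hypersurface, to show that $z_j/\|z_j\|_{L^2(M)}$ cannot concentrate there. If it were defined, it would converge to a non-zero linear function on the hyperplane, and the anisotropy would make it orthogonal to all linear functions.

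Theorem \ref{thm:fixed} is simpler. A generic metric in dimension $8$ has finitely many minimal hypersurfaces of bounded index and area. On each of them we insert a tiny local model, which contains a Simons cone and has barriers that force nearby hypersurfaces through the vertex.

\subsection{Structure of the paper}

Section \ref{prelim} lists the results that we quote. The metric of Theorem \ref{thm:main} is defined in Section \ref{metric}, and the integral estimates are in Section \ref{estimates}. The three steps above occupy Sections \ref{area}, \ref{collapse} and \ref{conclusion}. Section \ref{fixed}, which depends only on Section \ref{prelim}, contains the proof of Theorem \ref{thm:fixed}.

\section{Preliminaries}\label{prelim}

A \emph{minimal hypersurface} in $N^{n+1}$ is a connected, smoothly embedded hypersurface $M$ of finite area, stationary in $N$, with $\dim(\overline M\setminus M)\leq n-7$. We take $M$ to be the whole regular part of $\overline M$ and call it \emph{smooth} if $\overline M=M$. The index is computed with variations compactly supported in $M$.

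The $p$-parameter minmax yields a sum of minimal hypersurfaces with integer multiplicities, of total mass $\omega_p$, each of index at most $p$. See \cite{GG,Gas,Hie,Dey} for the Allen--Cahn construction and \cite{Li} for the Almgren--Pitts one. Thus Corollary \ref{cor:minmax} follows from Theorem \ref{thm:main}.

Besides the monotonicity formula, the constancy theorem and Allard's compactness and regularity theorems \cite{Sim}, we use the following.

\begin{description}
\item[(CW)] \cite{CW} If $N$ is closed and orientable with $\Ric\geq K>0$, and $M$ is a smooth orientable minimal hypersurface, then $\lambda_1(M)\geq K/2$.

\item[(H)] Let $W\neq0$ be a rectifiable $(d-1)$-varifold in $\R^d$ with density at least $1$ almost everywhere, stationary for the weight $e^{-|t|^2/2}$. If $\int e^{-|t|^2/2}d\|W\|\leq(2\pi)^{(d-1)/2}$, then $W$ is a hyperplane through $0$ with multiplicity $1$. This is the equality case in Huisken's monotonicity formula \cite{Hui,Ilm}, applied to the shrinking flow generated by $W$.

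\item[(SS)] \cite{SS} Two-sided stable minimal hypersurfaces in an open set, with locally bounded area, subconverge to a stationary integral varifold whose support is smooth outside a set of dimension at most $n-7$. Near regular points the convergence is smooth and graphical, with finitely many sheets.

\item[(MP)] \cite{SW,Wh10} Suppose that, near $p$, the support of a stationary $n$-varifold lies in a closed domain with smooth, weakly mean convex boundary, and touches the boundary at $p$. Then it contains a neighbourhood of $p$ in the boundary.

\item[(LW)] \cite{LW,Wh17} For a generic metric on a closed $8$-manifold, every minimal hypersurface of finite index is smooth, and its two-sided cover has no non-zero Jacobi field.
\end{description}

\section{The metric}\label{metric}

Fix $k$ and an even integer $d\geq k+4$. The parameters are a large integer $m$ and a number $\delta$, with
$$\ka=\frac{m-1}{2},\qquad \eps=\ka^{-1/4},\qquad 0<\delta\leq\frac1\ka .$$
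In Sections \ref{metric}--\ref{area} and \ref{conclusion}, constants $C$ depend only on $d$, and $m$ is large in terms of $d$.

For $x\in[0,\pi]$ set
$$s=\sin x,\qquad a=s\Big(1+\frac{s^2}{\delta^2}\Big)^{-1/4},\qquad \beta=\frac{\delta^2}{\delta^2+s^2},\qquad \theta=\frac{1+\beta}{2}.$$
Then $a'/a=\theta\cot x$, $a^2\leq\delta s$ and $\beta\leq\delta/s$. Let $Y$ be the sphere $S^m$ with the smooth metric $\ka(dx^2+a^2g_{S^{m-1}})$. We call the spheres $\{x=\text{const}\}$ \emph{fibres}. Ambient derivatives are denoted by $D$. The function $y=\sqrt\ka\cos x$ satisfies
\begin{equation}\label{eq:y}
|Dy|^2=s^2=1-\frac{y^2}{\ka},\qquad \Delta y=-\Big(1+\beta+\frac1\ka\Big)y,
\end{equation}
and $D^2y$ has eigenvalue $-y/\ka$ in the direction $\partial_x$ and $-\theta y/\ka$ along the fibre.

Let $(N,g_0)=Y^d$, of dimension $n+1=dm$. A subscript $i$ on $x,s,\beta,y$ refers to the $i$-th factor. For a tangent vector $\nu$, let $\nu_i$ be its component along the $i$-th fibre and $\nu^F=\sum_i\nu_i$. Define
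$$z_{2i-1}=\frac{y_{2i-1}-y_{2i}}{\sqrt2},\qquad z_{2i}=\frac{y_{2i-1}+y_{2i}}{\sqrt2},\qquad V=\frac\eps2\sum_{j=1}^d j\,z_j^2 .$$
The map $z:N\to\R^d$ is $1$-Lipschitz, and $|z|^2=|y|^2\leq d\ka$. The metric of Theorem \ref{thm:main} is
$$g=g_{m,\delta}=e^{-2V/n}g_0 ,$$
for suitable $m$ and $\delta$. All computations will be made in $g_0$. The $g$-area of a hypersurface is $\int e^{-V}d\Hc^n$.

\begin{lem}\label{lem:ricci}
We have $0\leq V/n\leq C\eps$ and $\Ric_g\geq(1-C\eps)g_0$. Moreover, for $|\nu|=1$,
\begin{equation}\label{eq:BE}
(\Ric_{g_0}+D^2V)(\nu,\nu)\geq 1-C\eps+\sum_i\frac{s_i}{2\delta}|\nu_i|^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\theta'\cot x\leq0$ and $\frac12\leq\theta\leq1$,
$$-\frac{a''}{a}=\frac{\theta}{s^2}-\theta'\cot x-\theta^2\cot^2x\geq\theta\geq\frac12 .$$
Since $|a'|\leq|\cos x|$, we also have $(1-a'^2)/a^2\geq s^2/a^2\geq\max\{1,s/\delta\}$. The Ricci curvature of $Y$ is therefore at least $1$ in the direction $\partial_x$, and at least $1+s/(2\delta)$ along the fibre.

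From $\|D^2z_j\|\leq|z|/\ka$ (operator norm) we get $\|D^2V\|\leq C\eps$, and (\ref{eq:BE}) follows. As $n\geq\ka$, the quantities $V/n$, $|DV|^2/n$ and $|\Delta V|/n$ are at most $C\eps$. The formula for the Ricci tensor under a conformal change gives the bound on $\Ric_g$.
\end{proof}

\begin{lem}\label{lem:singular}
No smooth closed hypersurface of $N$ is contained in a set $\{z_j=0\}$.
\end{lem}

\begin{proof}
By symmetry we may consider $\Gamma=\{z_1=0\}=\{x_1=x_2\}$. Let $S\subset\Gamma$ be the subset where $x_1\in\{0,\pi\}$; it has codimension $2m$ in $N$. The set $\Gamma\setminus S$ is a connected hypersurface, dense in $\Gamma$. A smooth closed hypersurface contained in $\Gamma$ would thus be all of $\Gamma$. In normal coordinates at the poles, however, $\Gamma$ is $\{(\xi,\zeta)\in\R^m\times\R^m:|\xi|=|\zeta|\}\times Y^{d-2}$, which is not smooth.
\end{proof}

\section{Integral estimates on a minimal hypersurface}\label{estimates}

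Let $M$ be a smooth minimal hypersurface of $(N,g)$. Since $N$ is simply connected, $M$ bounds a domain; let $\nu$ be the outer $g_0$-unit normal. Let $\mu$ be the probability measure on $M$ proportional to $e^{-V}\Hc^n$, and let $\nabla$ be the gradient on $M$. We write
$$\|f\|=\|f\|_{L^2(\mu)},\qquad \|f\|_1=\|f\|+\|\nabla f\| .$$
The operator $\Lc f=\Delta_Mf-\nabla V\cdot\nabla f$ is symmetric in $L^2(\mu)$. By minimality, for a function $\phi$ on $N$,
$$\Lc\phi=\Delta\phi-D^2\phi(\nu,\nu)-DV\cdot D\phi .$$
In particular, by (\ref{eq:y}),
\begin{equation}\label{eq:Ly}
\Lc y_i=-c_iy_i-DV\cdot Dy_i,\qquad 1\leq c_i\leq3,\qquad |DV\cdot Dy_i|\leq C\eps s_i^2|z| .
\end{equation}
The first inequality of the next lemma is familiar from the study of self-shrinkers, see \cite{Eck}.

\begin{lem}\label{lem:hardy}
Let $f$ be Lipschitz on $M$, let $p\in\R^d$, and let $\pi$ be an orthogonal projection of $\R^d$ of rank at least $4$. Then
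\begin{gather}
\big\||z|f\big\|\leq C\|f\|_1,\label{eq:tail}\\
\|f/s_i\|\leq C\|f\|+C\ka^{-1/2}\|\nabla f\|,\qquad \|s_i^{-2}\|\leq C,\label{eq:axis}\\
\int_{\{|z|^2\leq\ka/8\}}\frac{f^2}{|\pi(z-p)|^2}\,d\mu\leq C\|f\|_1^2 .\label{eq:subspace}
\end{gather}
In particular $\|z_j\|_1\leq C$ and $\int|z|^4d\mu\leq C$.
\end{lem}

\begin{proof}
By (\ref{eq:Ly}), $\Lc|z|^2\leq 2d-|z|^2$. Multiplying by $f^2$ and integrating by parts,
$$\big\||z|f\big\|^2\leq2d\|f\|^2+4\big\||z|f\big\|\,\|\nabla f\| .$$
This is (\ref{eq:tail}). The last assertion follows by taking $f=1$ and $f=|z|$.

Suppose that $\phi\geq0$ is smooth, $|\nabla\phi|^2\leq4\phi$, and $\Lc\phi\geq\alpha-G\phi$ on $\spt f$, for a constant $\alpha>4$ and a function $G\geq0$. These conditions persist if we add a positive constant to $\phi$, so we may assume $\phi>0$. Multiply by $f^2/\phi$ and integrate by parts. With $I=\|f/\sqrt\phi\|$ we find $(\alpha-4)I^2\leq4I\|\nabla f\|+\|\sqrt Gf\|^2$, hence
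\begin{equation}\label{eq:hardy}
\|f/\sqrt\phi\|\leq\frac{4}{\alpha-4}\|\nabla f\|+\frac{1}{\sqrt{\alpha-4}}\|\sqrt Gf\| .
\end{equation}

For $\phi=\ka s_i^2=\ka-y_i^2$, (\ref{eq:Ly}) gives $\Lc\phi\geq2y_i^2-C\eps\phi-2s_i^2\geq2\ka-3\phi$. Then (\ref{eq:hardy}) is the first part of (\ref{eq:axis}). Apply it to $f=(s_i^2+\sigma)^{-1/2}$, $\sigma>0$, for which $|\nabla f|\leq\ka^{-1/2}f/s_i$. Absorbing the gradient term, we get $\|f/s_i\|\leq C\|f\|\leq C\|1/s_i\|\leq C$. Now let $\sigma\to0$.

Finally let $\phi=|\pi(z-p)|^2$. The squared norm of $D(\pi z)$ is at least $4-|z|^2/\ka$, and its normal part contributes at most $1$. Also $|\Lc z|\leq C|z|$. On $\{|z|^2\leq\ka/4\}$ we therefore have
$$\Lc\phi\geq\tfrac{11}{2}-C|z|\sqrt\phi\geq5-C|z|^2\phi .$$
Apply (\ref{eq:hardy}) to $f$ times a cutoff function of $|z|$, and use (\ref{eq:tail}). This gives (\ref{eq:subspace}).
\end{proof}

Each $z_j$ is almost an eigenfunction of $\Lc$. It is essential that the error be small \emph{relative to $z_j$}, since $\|z_j\|$ may be arbitrarily small.

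\begin{lem}\label{lem:eigen}
Write $\Lc z_j=-(1+j\eps)z_j+E_j$. Then:
\begin{enumerate}
\item[(i)] $\|z_j\|_1\leq C\|z_j\|$;
\item[(ii)] $\int|E_jf|\,d\mu\leq C\ka^{-1/2}\|z_j\|\,(1+\|f\|_1)$ whenever $|f|\leq\sqrt{d\ka}$;
\item[(iii)] $\big|\int z_iz_j\,d\mu\big|\leq C\ka^{-1/4}\|z_j\|$ for $i\neq j$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute for $j=1$; the other cases differ only by signs and labels. Set $r=|Dz_1|$, so that $r^2=(s_1^2+s_2^2)/2$, and $\bar\beta=\beta_1+\beta_2$. We claim that, where $r>0$,
\begin{equation}\label{eq:E}
|E_1|\leq C\Big(\frac{1+|z|^2}{\ka}|z_1|+\frac{\bar\beta+\ka^{-1}}{r^2}|z_1|+\frac{|\nabla z_1|}{\sqrt\ka\,r}\Big).
\end{equation}
There are three terms in $\Lc z_1$. First, $\Delta z_1=-(1+\ka^{-1})z_1-(\beta_1y_1-\beta_2y_2)/\sqrt2$, and
$$\beta_1y_1-\beta_2y_2=\frac{\delta^2(1+\delta^2+\cos x_1\cos x_2)}{(\delta^2+s_1^2)(\delta^2+s_2^2)}\,(y_1-y_2).$$
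The fraction is at most $3\bar\beta/r^2$. Second, $|Dz_1|^2=1-(z_1^2+z_2^2)/(2\ka)$ and $Dz_1\cdot Dz_2=-z_1z_2/\ka$, so
$$|DV\cdot Dz_1-\eps z_1|\leq C|z|^2|z_1|/\ka .$$
Third, let $\nu_0=Dz_1/r$. The sine of the angle between $\nu$ and $\nu_0$ is $|\nabla z_1|/r$, and $\|D^2z_1\|\leq\ka^{-1/2}$. Hence $D^2z_1(\nu,\nu)$ differs by at most $2\ka^{-1/2}|\nabla z_1|/r$ from
$$D^2z_1(\nu_0,\nu_0)=-\frac{y_1s_1^2-y_2s_2^2}{2\sqrt2\,\ka r^2}.$$
The last quantity is at most $|z_1|/(\ka r^2)$ in modulus, because $ys^2=y-y^3/\ka$ is a $2$-Lipschitz function of $y$. This proves (\ref{eq:E}).

Since $1/r\leq\sqrt2/s_1$, estimates (\ref{eq:E}), (\ref{eq:tail}) and (\ref{eq:axis}) give
\begin{equation}\label{eq:Ef}
\int|E_1f|\,d\mu\leq C\ka^{-1/2}\|z_1\|_1\|f\|_1+C\int\frac{\bar\beta\,|z_1f|}{r^2}\,d\mu .
\end{equation}
Take $f=z_1$ and use (\ref{eq:axis}) on the last term:
$$\|\nabla z_1\|^2=-\int z_1\Lc z_1\,d\mu\leq C\|z_1\|^2+C\ka^{-1/2}\|z_1\|_1^2 .$$
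This gives (i). Next, $\beta_i/r\leq\sqrt2\,\delta/s_i^2$ for $i=1,2$, so $\|\bar\beta/r\|\leq C\delta\leq C/\ka$ by (\ref{eq:axis}). Consequently
\begin{equation}\label{eq:beta}
\int\frac{\bar\beta\,|uf|}{r^2}\,d\mu\leq C\ka^{-1/2}\|u\|_1\qquad\text{if }|f|\leq\sqrt{d\ka}.
\end{equation}
With $u=z_1$ this gives (ii).

By the symmetry of $\Lc$,
$$\eps|i-j|\,\Big|\int z_iz_j\,d\mu\Big|\leq\int|E_jz_i|\,d\mu+\int|E_iz_j|\,d\mu .$$
Both integrals are at most $C\ka^{-1/2}\|z_j\|$, by (\ref{eq:Ef}), (i), and (\ref{eq:beta}) with $u=z_j$, $f=z_i$. Since $\eps=\ka^{-1/4}$, (iii) follows.
\end{proof}

\section{The index bounds the area}\label{area}

Set
$$v_{m,\delta}=\big((\ka\delta)^\ka|S^{m-1}|\big)^d,\qquad \gamma_d=(2\pi)^{(d-1)/2}.$$
The number $\gamma_d$ is the Gaussian area of a hyperplane through the origin.

\begin{Prop}\label{prop:area}
There are numbers $\eta_m\to0$ such that, for large $m$ and all $\delta\leq1/\ka$, every smooth minimal hypersurface of $(N,g_{m,\delta})$ of index at most $k$ has area at most $(1+\eta_m)\gamma_d\,v_{m,\delta}$.
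\end{Prop}

\begin{proof}
Consider any sequence of such hypersurfaces $M$, with $m\to\infty$ and arbitrary $\delta\leq 1/\ka$. It suffices to prove the bound, with $o(1)$ in place of $\eta_m$, along a subsequence.

\medskip
\textit{The second fundamental form is small.} The index of $M$ is that of the form
$$Q(f)=\int|\nabla f|^2-\big(|A|^2+(\Ric_{g_0}+D^2V)(\nu,\nu)\big)f^2\,d\mu ,$$
where $A$ is the second fundamental form in $g_0$. Let $q=|A|^2+\sum_is_i|\nu_i|^2/(2\delta)$. For a unit vector $e\in\R^d$, Lemma \ref{lem:eigen}(ii) gives $\|\nabla(e\cdot z)\|^2\leq\|e\cdot z\|^2+C\eps$. By (\ref{eq:BE}),
$$Q(e\cdot z)\leq C\eps-\int q\,(e\cdot z)^2\,d\mu .$$
The quadratic form $e\mapsto Q(e\cdot z)$ has at most $k$ negative eigenvalues, so it is non-negative on a subspace of dimension $d-k\geq4$. If $\pi$ is the projection onto that subspace, then
\begin{equation}\label{eq:q}
\int q\,|\pi z|^2\,d\mu\leq C\eps .
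\end{equation}

\textit{The normal is almost constant.} Along a subsequence, $\pi\to\pi_\infty$ and the laws $z_\#\mu$ converge to a probability measure $\mu_\infty$. By (\ref{eq:subspace}), $|\pi_\infty z|^{-2}$ is $\mu_\infty$-integrable. Hence
\begin{equation}\label{eq:capacity}
\lim_{\tau\to0}\ \limsup_{m\to\infty}\ \tau^{-2}\mu(\{|\pi z|\leq\tau\})=0 .
\end{equation}
Let $\chi=\min\{1,|\pi z|/\tau\}$ and $w_j=\nu\cdot Dz_j$. We have $|w_j|\leq1$ and $|\nabla w_j|\leq|A|+\ka^{-1/2}$, so (\ref{eq:q}) gives
$$\|\nabla(\chi w_j)\|\leq\tau^{-1}\mu(\{|\pi z|\leq\tau\})^{1/2}+C\tau^{-1}\sqrt\eps+\ka^{-1/2}.$$
By (CW) and Lemma \ref{lem:ricci}, $\operatorname{Var}_\mu f\leq3\|\nabla f\|^2$ for all $f$. Apply this to $\chi w_j$, let $m\to\infty$ and then $\tau\to0$. By (\ref{eq:capacity}), we get $\operatorname{Var}_\mu w_j\to0$.

Moreover, as $1-s_i\leq 1-s_i^2=y_i^2/\ka$,
$$1\geq\sum_jw_j^2\geq1-|\nu^F|^2-\frac{|z|^2}{\ka}\geq1-\sum_is_i|\nu_i|^2-\frac{2|z|^2}{\ka}.$$
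By (\ref{eq:q}) and (\ref{eq:capacity}), the integral of the right-hand side tends to $1$. So the vector $e\in\R^d$ with components $e_j=\int w_j\,d\mu$ satisfies $|e|\to1$.

\medskip
\textit{The flux.} Let $X=e^{-V}D(e\cdot z)$. The integral of $\dv X$ over $N$ vanishes, and $M$ bounds a domain. Therefore
$$|e|^2\operatorname{Area}_g(M)=\int_MX\cdot\nu\,d\Hc^n\leq\frac12\int_N|\dv X| .$$
By (\ref{eq:y}), $|\dv X|\leq|e\cdot z|+C(\eps+\sum_i\beta_i)|z|$. Since $a^2\leq\delta s$, the volume measure of $N$ projects to a measure bounded by $v_{m,\delta}\prod_is_i^{\ka-1}\,dy$. Also $\beta_is_i^{\ka-1}\leq\delta s_i^{\ka-2}$, and
$$s_i^{\ka-1}\leq s_i^{\ka-2}\leq\exp\Big(-\frac{\ka-2}{2\ka}\,y_i^2\Big).$$
It follows that
$$\frac{1}{2v_{m,\delta}}\int_N|\dv X|\leq\frac12\int_{\R^d}|e\cdot z|\,e^{-|z|^2/2}\,dz+o(1)=\gamma_d+o(1).\qedhere$$
\end{proof}

\section{Collapsing the fibres}\label{collapse}

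In this section $m$ is fixed and $\delta\to0$. Constants may depend on $m$ and on the compact set under consideration.

Use the coordinates $t_i=\sqrt\ka\,(\pi/2-x_i)$, which range in an open cube $\mathcal Q\subset\R^d$. Let $F=(S^{m-1})^d$, with points $\omega=(\omega_1,\dots,\omega_d)$. On $\mathcal Q\times F\subset N$,
$$g_0=|dt|^2+\rho^2\sum_ib(t_i)^2g_{S^{m-1}},\qquad\rho=\sqrt{\ka\delta},$$
where $b=a/\sqrt\delta\leq1$ converges locally smoothly to $\sqrt s$. For a hypersurface $M$, set
$$\lambda=v_{m,\delta}^{-1}\,e^{-V}\Hc^n\llcorner M,\qquad M^\omega=\{t:(t,\omega)\in M\}.$$
The limiting weight on $\mathcal Q$ is $\varpi_m=e^{-V}\prod_is_i^\ka$. Fix $\eta_0>0$ so small that Allard's regularity theorem, for hypersurfaces in $\R^d$, applies to mass ratios below $1+3\eta_0$.

\begin{Prop}\label{prop:collapse}
Let $M=M_\delta$ be smooth minimal hypersurfaces of index at most $k$, for a sequence $\delta\to0$, with $\lambda(N)$ bounded. Along a subsequence, there are a set $P\subset\mathcal Q$ of at most $k$ points and a rectifiable $(d-1)$-varifold $W$ in $\mathcal Q$ such that:
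\begin{enumerate}
\item[(a)] $t_\#\lambda\to\varpi_m\|W\|$ in $\mathcal Q$. The varifold $W$ is stationary for the weight $\varpi_m$ and has density at least $1$ almost everywhere. Its support contains all limit points in $\mathcal Q$ of the sets $t(M_\delta)$.
\item[(b)] If $t_0\in\spt\|W\|\setminus P$ has density less than $1+\eta_0$, then near $t_0$ the varifold $W$ is a $C^1$ hypersurface with multiplicity $1$. There the slices $M^\omega$ converge to it in $C^1$ as single graphs, uniformly in $\omega$, and $|\nu^F|\to0$ uniformly.
\end{enumerate}
\end{Prop}

\begin{proof}
By the index bound we may pass to a subsequence and find $P$ as in the statement such that every point of $\mathcal Q\setminus P$ has a neighbourhood $U$ for which $M$ is eventually stable in $U\times F$.

\medskip
\textit{Step 1: $M$ is almost invariant.} Rotations of the $i$-th fibre preserve $g_0$ and $V$. Regarding $\nu_i$ as a vector in $\omega_i^\perp\subset\R^m$, the components of
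$$J=b(t_i)\,\omega_i\wedge\nu_i\in\Lambda^2\R^m$$
are therefore Jacobi fields on $M$. Let $\phi$ be a function of $t$, supported in $U$. Test stability with $|J|\phi$ and subtract the Jacobi equation multiplied by $J\phi^2$:
$$\int\phi^2\big(|\nabla J|^2-\big|\nabla|J|\big|^2\big)\,d\lambda\leq\int|J|^2|\nabla\phi|^2\,d\lambda .$$
Where $J\neq0$, the bracket equals $|J|^2|\nabla(\omega_i\wedge\hat\nu_i)|^2$, with $\hat\nu_i=\nu_i/|\nu_i|$. A unit vector $E$ tangent to the $i$-th fibre and orthogonal to $\nu_i$ is tangent to $M$. The derivative of $\omega_i\wedge\hat\nu_i$ along $E$ has component $(\rho b)^{-1}E\wedge\hat\nu_i$ in $\Lambda^2(\omega_i^\perp)$. So the bracket is at least $\rho^{-2}|J|^2$, and
$$\int\phi^2|J|^2\,d\lambda\leq\rho^2\int|J|^2|\nabla\phi|^2\,d\lambda .$$
Iterating with nested cutoffs, for every compact $K\subset\mathcal Q\setminus P$ and every $l$,
\begin{equation}\label{eq:tilt}
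\int_{K\times F}|\nu^F|^2\,d\lambda=O(\rho^l).
\end{equation}

\textit{Step 2: the limit.} Let $\nu^t=\nu-\nu^F$. The first variation formula for a vector field $Z(t)$, compactly supported in $\mathcal Q$, is
\begin{equation}\label{eq:first}
\int\dv Z-DZ(\nu^t,\nu^t)\,d\lambda=-\int\sum_iZ_i\Big(\frac{b'}{b}(t_i)\big(m-1-|\nu_i|^2\big)-\partial_iV\Big)d\lambda ,
\end{equation}
where the left-hand side uses Euclidean derivatives. The right-hand side is bounded by $C\int|Z|\,d\lambda$, and $|\nu^t|\leq1$. The usual choice of radial fields shows that
\begin{equation}\label{eq:mono}
r\mapsto e^{Cr}r^{1-d}\lambda(B_r(t)\times F)\quad\text{is non-decreasing}.
\end{equation}
In particular no mass concentrates over $P$. Push $\varpi_m^{-1}\lambda$ forward by the map $(t,(\nu^t)^\perp)$, defined where $\nu^t\neq0$, and let $W$ be a subsequential varifold limit. By (\ref{eq:tilt}) and (\ref{eq:first}), $t_\#\lambda\to\varpi_m\|W\|$ and $W$ is stationary for $\varpi_m$.

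If $t\in t(M)$, the ordinary monotonicity formula at scale $\rho$ gives $\lambda(B_\rho(t)\times F)\geq c\rho^{d-1}$. By (\ref{eq:mono}), limits of such points lie in $\spt\|W\|$. The density bound in (a) will follow from (b), and rectifiability then follows from Allard's rectifiability theorem.

\medskip
\textit{Step 3: regularity at scale $\rho$.} Let $t_0$ be as in (b). By (\ref{eq:mono}) there are a small ball $U$ about $t_0$ and $r_0>0$ such that, for small $\delta$,
$$\lambda(B_r(t)\times F)\leq(1+2\eta_0)\,\varpi_m(t_0)\,|B_1^{d-1}|\,r^{d-1}\qquad(t\in U,\ r\leq r_0).$$
Choose any points of $M\cap(U\times F)$ and rescale about them by $1/\rho$. The ambient spaces subconverge smoothly to a Riemannian product $\R^d\times F'$. The hypersurfaces subconverge to a non-zero stationary integral varifold. By (\ref{eq:tilt}), its tangent planes contain $TF'$.

Testing stationarity with functions times Killing fields of $F'$ shows that the limit is invariant under rotations of the fibres. It is thus $W'\times F'$, with $W'$ a stationary integral varifold in $\R^d$. If $U$ is small, all mass ratios of $W'$ are below $1+3\eta_0$. So $W'$ is a hyperplane with multiplicity $1$. By Allard's theorem the convergence is smooth.

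Hence, over the ball of radius $\rho$ about any point of $t(M)\cap U$, the hypersurface $M$ is the graph of a function $h(t',\omega)$ over a hyperplane times $F$, with uniform smooth bounds at scale $\rho$. Elliptic estimates for the Jacobi fields $J$ turn (\ref{eq:tilt}) into pointwise bounds: $D_\omega h$ and its first derivatives are $O(\rho^l)$ for every $l$.

\medskip
\textit{Step 4: regularity at a fixed scale.} Insert these bounds in the minimal surface equation for $h$. The terms that contain a derivative in $\omega$ are $O(\rho^l)$, and what remains says that the mean curvature of each slice $M^\omega\subset\R^d$ is bounded independently of $\delta$ and $\omega$. The same bounds show that all slices are $O(\rho^l)$-close to one another in $C^1$. They all converge to $W$ as varifolds near $t_0$. Allard's theorem in $\R^d$, applied to the slices in a fixed small ball about $t_0$, gives (b).
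\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main}}\label{conclusion}

For large $m$, the manifold $(N,g_{m,\delta})$ is simply connected and has positive Ricci curvature, by Lemma \ref{lem:ricci}. Suppose that Theorem \ref{thm:main} fails. Then, for all large $m$ and all $\delta\leq1/\ka$, it contains a smooth minimal hypersurface of index at most $k$. (We may pass to a connected component.)

\medskip
\textit{Convergence to a hyperplane.} For each large $m$, Propositions \ref{prop:area} and \ref{prop:collapse} give a varifold $W_m$ and a set $P_m$, with
$$\int\varpi_m\,d\|W_m\|\leq(1+\eta_m)\gamma_d .$$
As $\int|z|^2d\mu\leq C$, the support of $W_m$ meets a fixed ball. When $m\to\infty$ we have $\varpi_m\to e^{-|t|^2/2}$ and $y\to t$, locally smoothly. By Allard's compactness theorem and (H), a subsequence of $W_m$ converges to a hyperplane $\Pi$ through $0$, with multiplicity $1$. By the regularity theorem the convergence is locally graphical and $C^1$. So Proposition \ref{prop:collapse}(b) applies on larger and larger balls, away from $P_m$. We may assume that $P_m$ converges locally to a finite set $P$.

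Now choose $\delta=\delta_m$ small enough, along the subsequence of Proposition \ref{prop:collapse}, with $\rho\to0$. We obtain hypersurfaces $M=M_m$ which, over any compact subset of $\R^d\setminus P$, are eventually graphs over $\Pi\times F$ whose height and slope tend to $0$. In the resulting coordinates $(t',\omega)$, locally uniformly in $t'\in\Pi\setminus P$,
\begin{align*}
\lambda&=(1+o(1))\,e^{-|t'|^2/2}\,dt'\,d\omega,\\
|\nabla f|^2&=(1+o(1))\Big(|D_{t'}f|^2+\sum_i(\rho b(t_i))^{-2}|D_{\omega_i}f|^2\Big).
\end{align*}
Here $d\omega$ is the invariant probability measure on $F$. Together with Proposition \ref{prop:area}, the first formula shows that $\lambda(N)\to\gamma_d$. Hence $\mu$ converges, in the same sense, to the standard Gaussian probability measure $\gamma_\Pi$ on $\Pi$.

\medskip
\textit{The hyperplane is a coordinate hyperplane.} By Lemma \ref{lem:eigen}(iii) and the bound on fourth moments, $\int z_iz_j\,d\gamma_\Pi=0$ for $i\neq j$. The covariance matrix of $\gamma_\Pi$ is $\mathrm{Id}-e\otimes e$, where $e$ is the unit normal to $\Pi$. It is diagonal only if $\Pi=\{z_j=0\}$ for some $j$. Fix this $j$.

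\medskip
\textit{The contradiction.} By Lemma \ref{lem:singular}, $z_j$ does not vanish identically on $M$. So we can define
$$u=z_j/\|z_j\| .$$
By Lemma \ref{lem:eigen}(i), $\|u\|_1\leq C$. The first eigenvalue of $F$ is $m-1\geq1$, and $\rho\to0$. Therefore, locally over $\Pi\setminus P$, the difference between $u$ and its average over $F$ tends to $0$ in $L^2$. The averages are locally bounded in $H^1$, and subconverge locally in $L^2$ to a function $u_\infty$ on $\Pi\setminus P$.

No part of the $L^2$ norm of $u$ escapes to infinity, by (\ref{eq:tail}). No part of it concentrates over $P$, by (\ref{eq:subspace}) with $\pi=\mathrm{Id}$. Since points of $\Pi$ have zero capacity,
\begin{equation}\label{eq:norm}
u_\infty\in H^1(\gamma_\Pi),\qquad\int u_\infty^2\,d\gamma_\Pi=1 .
\end{equation}

Let $f\in C_c^\infty(\Pi\setminus P)$, regarded as a function on $M$. By Lemma \ref{lem:eigen}(ii),
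$$\int\nabla u\cdot\nabla f\,d\mu=(1+j\eps)\int uf\,d\mu+O(\ka^{-1/2}).$$
In the limit, $\int Du_\infty\cdot Df\,d\gamma_\Pi=\int u_\infty f\,d\gamma_\Pi$. By capacity this holds for all $f\in C_c^\infty(\Pi)$. So $u_\infty$ is an eigenfunction of the Ornstein--Uhlenbeck operator of $\Pi$ with eigenvalue $1$, that is, a linear combination of the $z_i$ with $i\neq j$.

On the other hand, Lemma \ref{lem:eigen}(iii) gives $|\int uz_i\,d\mu|\leq C\ka^{-1/4}$ for $i\neq j$. Hence $u_\infty$ is orthogonal to all these $z_i$, and $u_\infty=0$. This contradicts (\ref{eq:norm}) and proves Theorem \ref{thm:main}.\qed

\section{Fixed dimension: proof of Theorem \ref{thm:fixed}}\label{fixed}

\subsection{A local model}

Write points of $\R^8$ as $(x,t)\in\R^7\times\R$.

\begin{lem}\label{lem:model}
There are a smooth metric $h$ and a smooth function $\tau$ on $\R^8$, equal to the Euclidean metric and to $t$ outside a compact set, such that:
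\begin{enumerate}
\item[(i)] $\tau$ has exactly two critical points $p_0,p_1$, with $\tau(p_0)=0<\tau(p_1)$, and every level set, with these points removed, is connected;
\item[(ii)] in suitable coordinates near $p_0$, the set $\{\tau=0\}$ is the Simons cone;
\item[(iii)] the mean curvature $H=\dv(D\tau/|D\tau|)$ of the level sets satisfies $\tau H\geq0$;
\item[(iv)] at $p_1$, the trace of $D^2\tau$ is positive and exceeds its largest eigenvalue.
\end{enumerate}
\end{lem}

\begin{proof}
Modify $t$ in a compact set so as to create a cancelling pair of non-degenerate critical points $p_0,p_1$, of indices $4$ and $5$, with $p_0$ lower \cite[Lemma 8.2]{Mil}. After a vertical translation, $\tau(p_0)=0$. The level sets are obtained from $\R^7$ by surgeries on spheres of dimensions $3$ and $4$, which gives (i).

In a Morse chart at $p_0$ we have $\tau=|\xi|^2-|\zeta|^2$, with $\xi,\zeta\in\R^4$. Multiply $\tau$ by a non-decreasing function of $|\xi|^2+|\zeta|^2$ that equals its argument near $0$ and equals $1$ near the boundary of the chart. This creates no critical points and preserves the zero set, and now $\tau=|\xi|^4-|\zeta|^4$ near $p_0$. For the metric $|d\xi|^2+|d\zeta|^2$, as in \cite{DP},
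$$H=\frac{3\,\tau\,(|\xi|^2-|\zeta|^2)^2}{(|\xi|^6+|\zeta|^6)^{3/2}} .$$
Choose a metric that agrees with this one near $p_0$, is Euclidean outside a compact set, and gives $D^2\tau(p_1)$ the eigenvalues $3,3,3,-1,-1,-1,-1,-1$. Then (ii) and (iv) hold, and (iii) holds outside a compact set that contains no critical point.

Multiplying the metric by $e^{2f}$ preserves (iv) and replaces $H$ by $e^{-f}(H+7\partial_\nu f)$, where $\nu=D\tau/|D\tau|$. First take $f=-\tau H/(7|D\tau|)$, times a cutoff, to make $H=0$ on $\{\tau=0\}$. After this, $\tau H\geq0$ outside a compact set $K$ that contains no critical point, and $\tau H\geq-C\tau^2$ on $K$.

Next take $f=-L\chi(x)\psi(\tau)$, with $\chi,\psi\geq0$ compactly supported. We require $\sigma\psi'(\sigma)\leq0$ for all $\sigma$, and $\psi'(\sigma)=-\sigma$ on $\tau(K)$. We require $\chi=1$ over $K$ and over the region where the metric or $\tau$ has been modified. Then $\partial_\nu\chi=0$ everywhere, so $\tau\partial_\nu f\geq0$, and $\tau\partial_\nu f=L\tau^2|D\tau|$ on $K$. For large $L$ we obtain (iii).
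\end{proof}

\subsection{Inserting the model}

Let $g$ be a metric on $B$ as in (LW), let $\Sigma$ be a smooth minimal hypersurface and $p\in\Sigma$. Near $p$, $\Sigma$ is a leaf of a foliation by minimal hypersurfaces \cite[Appendix]{Wh87}. Following the orthogonal trajectories, we get coordinates $(x,t)$ centred at $p$, on a cylinder $\mathcal C_p=\overline D\times(-r,r)$, with
$$\Sigma=\{t=0\},\qquad g=\varphi^2dt^2+\gamma,\qquad\det\gamma=1,$$
and $g$ Euclidean at the origin. The slices $\{t=\text{const}\}$ are minimal for \emph{any} metric of this form.

In a ball of radius $C/j$ we interpolate $\varphi$ to $1$ and $\gamma$ to the identity, keeping $\det\gamma=1$. In the flat region so created we insert the model, scaled by $1/j$. We call this \emph{inserting the model at $p$}. It gives a metric $g_j\leq C_0g$, where for large $j$ the constant $C_0$ depends only on the model. It also gives a function $\tau_j$ on $\mathcal C_p$, equal to $t$ outside the ball. At a point where nothing is inserted we set $\tau_j=t$.

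Let $l=n-7$ and $T_j=\R^l/j^{-1}\mathbb Z^l$. Let $N_j$ be the Riemannian product of $(B,g_j)$ and $T_j$.

\begin{lem}\label{lem:max}
Let $S$ be the support of a stationary $n$-varifold in $N_j$, whose intersection with $\mathcal C_p\times T_j$ is compact and non-empty. If the maximum of $|\tau_j|$ on this intersection is positive, it is attained over $\partial D$.
\end{lem}

\begin{proof}
Suppose that the maximum is attained at a point where $\tau_j=c>0$; the other sign is easier. By (iv), near the critical point at a positive level, $D^2\tau_j$ has positive trace on every hyperplane of $TN_j$. So the maximum on $S$ is not attained over that point. By (iii) and (MP), the part of $S$ at level $c$ is open in the regular part of $\{\tau_j=c\}$. It is also closed, and by (i) it reaches $\partial D$.
\end{proof}

Set $\Lambda=C_0^{7/2}\omega_k(B,g)$. Let $\mathcal M$ be the set of minimal hypersurfaces of $(B,g)$ with index at most $k$ and area at most $\Lambda$.

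\begin{Prop}\label{prop:unique}
Let $\mathcal M'\subset\mathcal M$ be finite, possibly empty. For each $\Sigma\in\mathcal M'$ insert the model at one point of $\Sigma$ that lies on no other element of $\mathcal M$. Let $M_j\subset N_j$ be minimal hypersurfaces of index at most $k$ and area at most $\Lambda|T_j|$, for a sequence $j\to\infty$. Then there is $\Sigma\in\mathcal M$ such that, along a subsequence, $\overline{M_j}=\Sigma_j\times T_j$. Here $\Sigma_j=\Sigma$ if $\Sigma\notin\mathcal M'$, while for $\Sigma\in\mathcal M'$ the set $\Sigma_j$ is obtained from $\Sigma$ by replacing $\{t=0\}$ with $\{\tau_j=0\}$.
\end{Prop}

\begin{proof}
\textit{Convergence.} Along a subsequence there is a finite set $P\subset B$, containing the insertion points, such that every other point has a ball $U$ about it with $M_j$ eventually stable in $U\times T_j$.

For large $j$ the cycle $M_j$ bounds mod $2$ in $U\times T_j$. Otherwise it would meet almost every circle in one of the coordinate directions of $T_j$, and its area would be at least $j|U||T_j|$. So $M_j$ is two-sided there. It carries a positive supersolution of the Jacobi equation, hence its lift to $U\times\R^l$ is stable too. The lifts have locally bounded area.

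By (SS), the lifts subconverge away from $P$. The limit is invariant under all translations of $\R^l$, so it is $W\times\R^l$, with $W$ an integral varifold in $B\setminus P$ of mass at most $\Lambda$ whose singular set has dimension at most $0$. By the monotonicity formula, $W$ is stationary across $P$. Each component of its regular part has index at most $k$: negative directions can be taken to vanish near $P$, and they persist along the sequence. By (LW) the closure of each component is smooth. By the maximum principle two such closures cannot meet in a set of dimension $0$. So $\spt\|W\|$ is a disjoint union of elements of $\mathcal M$.

The projections of $\overline{M_j}$ to $B$ are connected. Their Hausdorff limit is therefore either a single $\Sigma\in\mathcal M$ or a point of $P$. The second case cannot occur. At a point where nothing is inserted this follows from monotonicity for the lifts. At an insertion point, Lemma \ref{lem:max} would give $\overline{M_j}\subset\{\tau_j=0\}$, and by the constancy theorem $M_j$ would reach $\partial D$.

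\medskip
\textit{Equality.} We use the Jacobi field argument familiar from \cite{Sha}. Choose disjoint cylinders $\mathcal C_p$ about the points of $P\cap\Sigma$, containing no other point of $P$. Let $\sigma_j$ be the maximal distance from $\Sigma\times T_j$ of the points of $\overline{M_j}$ that lie outside the cylinders of half the radius. By Lemma \ref{lem:max},
\begin{equation}\label{eq:trap}
|\tau_j|\leq C\sigma_j\qquad\text{on }\overline{M_j}\cap(\mathcal C_p\times T_j).
\end{equation}

Let $\tilde\Sigma$ be the two-sided cover of $\Sigma$, and let $\tilde P$ be the preimage of $P$. Over compact subsets of $(\tilde\Sigma\setminus\tilde P)\times\R^l$, the top sheet of the lift of $M_j$ is the graph of a function $h_j$ that tends to $0$ smoothly. By (\ref{eq:trap}), on each such set we eventually have $|h_j|\leq C\sigma_j$, with $C$ independent of the set. Since $\tilde\Sigma$ carries both normals, $|h_j|$ attains the value $\sigma_j$ on a fixed compact set.

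If $\sigma_j>0$ along a subsequence, then $h_j/\sigma_j$ subconverges to a bounded, non-zero Jacobi field. It is independent of the $\R^l$ variable and extends across $\tilde P$. This contradicts (LW). So $\sigma_j=0$ for large $j$, and (\ref{eq:trap}) gives $\overline{M_j}\subset\Sigma_j\times T_j$. The regular part of $\Sigma_j$ is connected, and equality follows from the constancy theorem.
\end{proof}

\subsection{Conclusion}

Apply Proposition \ref{prop:unique} first with $\mathcal M'=\emptyset$ and $l=0$. It shows that every sequence in $\mathcal M$ has a constant subsequence, so $\mathcal M$ is finite. Distinct elements of $\mathcal M$ meet in nowhere dense subsets, and we can therefore take $\mathcal M'=\mathcal M$.

With this choice and $l=n-7$, for all large $j$ every minimal hypersurface of $N_j$ with index at most $k$ and area at most $\Lambda|T_j|$ has closure $\Sigma_j\times T_j$, for some $\Sigma\in\mathcal M$. By Lemma \ref{lem:model}, $\Sigma_j$ has exactly one singular point. Finally, taking products of sweepouts of $B$ with $T_j$,
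$$\omega_k(N_j)\leq\omega_k(B,g_j)\,|T_j|\leq C_0^{7/2}\omega_k(B,g)\,|T_j|=\Lambda|T_j| .$$
So $N_j$ has the property stated in Theorem \ref{thm:fixed}.\qed

\begin{thebibliography}{99}
\small
\bibitem{Bel} C. Bellettini, \emph{Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature}, arXiv:2004.10112.
\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).
\bibitem{CGSST} R. Caniato, M. Gaudet, L. Sarnataro, F. Schulze, T. Talipov, \emph{Generic existence of a smooth minimal hypersurface under positive Ricci curvature in dimensions 9, 10, and 11}, arXiv:2612.24833.
\bibitem{CLS} O. Chodosh, Y. Liokumovich, L. Spolaor, \emph{Singular behavior and generic regularity of min-max minimal hypersurfaces}, Ars Inven. Anal. (2022).
\bibitem{CW} H. I. Choi, A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).
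\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem{dDP} J. de Dios Pont, \emph{Convex sets can have interior hot spots}, preprint (2024).
\bibitem{DP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009).
\bibitem{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).
\bibitem{Eck} K. Ecker, \emph{Logarithmic Sobolev inequalities on submanifolds of Euclidean space}, J. Reine Angew. Math. 522 (2000).
\bibitem{Gas} P. Gaspar, \emph{The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. 30 (2020).
\bibitem{GG} P. Gaspar, M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).
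\bibitem{Gua} M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).
\bibitem{Hie} F. Hiesmayr, \emph{Spectrum and index of two-sided Allen--Cahn minimal hypersurfaces}, Comm. Partial Differential Equations 43 (2018).
\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Ilm} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995).
\bibitem{KMN} D. Ketover, F. C. Marques, A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. 115 (2020).
\bibitem{Li} Y. Li, \emph{An improved Morse index bound of min-max minimal hypersurfaces}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{LW} Y. Li, Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, Invent. Math. (2025).
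\bibitem{MSN} K. Marshall-Stevens, G. Niu, \emph{Isoperimetry by stretching}, arXiv:2603.12363.
\bibitem{Mil} J. Milnor, \emph{Lectures on the h-cobordism theorem}, Princeton University Press, 1965.
\bibitem{Pit} J. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
\bibitem{Ram} A. Ram\'{\i}rez-Luna, \emph{Orientability of min-max hypersurfaces in manifolds of positive Ricci curvature}, preprint (2019).
\bibitem{SS} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{Sha} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).
\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Sma} N. Smale, \emph{Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds}, Invent. Math. 135 (1999).
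\bibitem{SW} B. Solomon, B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).
\bibitem{Wh87} B. White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987).
\bibitem{Wh10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).
\bibitem{Wh17} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\bibitem{Zhou} X. Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, J. Differential Geom. 105 (2017).
\end{thebibliography}

\end{document}
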